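\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{enumerate,amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}

\newcommand\ringO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\bC{\mathbf C}\newcommand\bG{\mathbf G}\newcommand\bH{\mathbf H}
\newcommand\bK{\mathbf K}\newcommand\bL{\mathbf L}\newcommand\bM{\mathbf M}
\newcommand\bP{\mathbf P}\newcommand\bS{\mathbf S}\newcommand\bT{\mathbf T}
\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}
\newcommand\op{\mathrm{op}}\newcommand\ad{\mathrm{ad}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\br}{br}
\renewcommand\le{\leqslant}\renewcommand\ge{\geqslant}

\title{Central fusion control and Morita equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

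\begin{document}
\maketitle

\begin{abstract}
We prove the block-theoretic $Z^*$-conjecture stated by Biland. Let $e$ be a $p$-block of a finite group $G$, and let $(P,e_P)$ be an $e$-subpair whose centraliser controls the fusion of $e$. Then the block algebras $\ringO Ge$ and $\ringO C_G(P)e_P$ are Morita equivalent, through a bimodule with endo-permutation source. There is no condition on the prime or on the defect group.

The proof uses the classification of finite simple groups. We show that the bimodules of Bonnaf\'e and Rouquier have endo-permutation sources and extend, up to a central $p'$-extension, to arbitrary overgroups. This reduces any block to a block of a group whose centre contains the centre of the fusion system.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $G$ be a finite group and $p$ be a prime. By the $Z^*_p$-theorem, a $p$-subgroup $P$ whose centraliser controls the $p$-fusion of $G$ becomes central in $G/O_{p'}(G)$. This is due to Glauberman \cite{Gl} for $p=2$, and depends on the classification of finite simple groups for odd $p$ \cite[Remark 7.8.3]{GLS}. It implies that $G$ and $C_G(P)$ have isomorphic principal blocks.

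Let $\ringO$ be a complete discrete valuation ring whose residue field is algebraically closed of characteristic $p$; we allow $\ringO$ to be that field. The $Z^*_e$-conjecture of Biland \cite{Bi}, which makes precise an expectation of Kessar and Linckelmann \cite{KL02}, predicts a Morita equivalence for an arbitrary block $e$ of $\ringO G$. Biland obtained a stable equivalence of Morita type under two further hypotheses. The first is strong control, in which $O_{p'}(C_G(Q))$ replaces $C_G(Q)$ in condition $(*)$ below. The second is that the defect group is abelian, or that $p$ is odd and its elementary abelian subgroups of rank at least $2$ form a connected poset. We remove both hypotheses and prove the conjecture itself.

\begin{thm}\label{thm:main}
Let $e$ be a block of $\ringO G$, and let $(P,e_P)$ be an $e$-subpair contained in a maximal $e$-subpair $(D,e_D)$. Assume that $D\le C_G(P)$ and that
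\[
N_G(Q,e_Q)\le C_G(Q)\,C_G(P)\quad\text{for every subpair }(Q,e_Q)\le(D,e_D).\tag{$*$}
\]
Then $\ringO Ge$ and $\ringO C_G(P)e_P$ are Morita equivalent, through a bimodule with endo-permutation source.
\end{thm}

A Morita equivalence was known for principal blocks, for nilpotent blocks by Puig's theorem, when $G=O_{p'}(G)C_G(P)$ by work of K\"ulshammer and Robinson (see \cite[\S4]{Bi}), and when $D$ is quaternion of order $8$ \cite{KL02}. The centres of the two blocks are compared in \cite{KOW}. The equality of their numbers of simple modules would also follow from Alperin's weight conjecture, a proof of which is announced in \cite{OA}; we do not use it.

Following Puig \cite{Pu}, we call a Morita equivalence \emph{basic} if it is induced by a bimodule with endo-permutation source. Instead of gluing local equivalences as in \cite{Bi}, we change the group until $P$ becomes central.

\begin{thm}\label{thm:reduced}
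Every block is basically Morita equivalent to a block $e'$ of a finite group $G'$ with the following properties.
\begin{enumerate}[(i)]
\item If a component of $G'$ is a quotient of a simply connected finite reductive group of characteristic different from $p$, then its block below $e'$ is isolated.
\item The centre of the fusion system of $e'$ is contained in $Z(G')$.
\end{enumerate}
\end{thm}

Part (i) is proven in Sections \ref{sec:ext} and \ref{sec:jordan}. It builds on the Jordan decomposition of blocks of Bonnaf\'e, Dat and Rouquier \cite{BR,BDR}. Extensions of these equivalences to certain overgroups were constructed by Ruhstorfer \cite{Ru}, from whom we borrow the use of restriction of scalars, and by Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS}. We need arbitrary overgroups. We also need the sources to be endo-permutation modules, a point recorded as unknown in \cite{EEKLS,Li26}; this is Lemma \ref{lem:source}.

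For part (ii), we show that a central element of the fusion system centralises every component. Section \ref{sec:fusion} compares the fusion in a component with the fusion in the whole group. Section \ref{sec:lie} treats isolated blocks, using their classification. Section \ref{sec:rest} treats the other components, using their tabulated local subgroups. Both theorems are deduced in Section \ref{sec:end}.

\section{Notations and quoted results}\label{sec:not}

Until the last proof we work over $k=\overline{\mathbb F}_p$. We refer to \cite{Li} for block theory. We write $\br_Q$ for the Brauer morphism and $\Br_Q$ for the Brauer functor. Given a maximal subpair $(D,e_D)$ of a block $e$ of $G$, we denote by $(Q,e_Q)$ its subpair on a subgroup $Q\le D$, and by $\cF$ the fusion system on $D$. Its centre $Z(\cF)$ consists of the elements $z\in Z(D)$ such that $N_G(Q,e_Q)\le C_G(Q)C_G(z)$ for all $Q\le D$. By Alperin's fusion theorem, it is enough to test centric subgroups. We use the following facts.

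\begin{enumerate}[({B}1)]
\item Basic Morita equivalence is an equivalence relation. A basic equivalence between $e$ and $e'$ induces an isomorphism of defect groups that identifies the fusion systems. For corresponding subgroups $Q$ and $Q'$, the blocks $e_Q$ and $e'_{Q'}$ of the centralisers are basically equivalent (\cite[\S7]{Pu}, \cite{PZ07}).
\item A basic equivalence over $k$ lifts to a basic equivalence over the ring of Witt vectors $W(k)$ \cite[Theorem 1.13]{KL18}.
\item Let $e$ cover a block $f$ of a normal subgroup $N$. Then $e$ is basically equivalent to a block of the stabiliser of $f$ (Fong--Reynolds). If $f$ is $G$-stable and nilpotent with defect group $R$, then $e$ is basically equivalent to a block of a central $p'$-extension of a group of order $|R|\,|G:N|$ \cite{KP,PZ12}.
\end{enumerate}

Set $m(G)=|G:O_{p'}(Z(G))|$. We call $(G,e)$ \emph{minimal} if $(m(G),|G|)$ is lexicographically least in its basic equivalence class. The following reduction is standard.

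\begin{lem}\label{lem:min}
Let $(G,e)$ be minimal. Every block of a normal subgroup $N$ that is covered by $e$ is $G$-stable, and if it is nilpotent then $N\le O_p(G)Z(G)$. The group $O_{p'}(G)$ is central and acts on $kGe$ by a faithful character.
\end{lem}

\begin{proof}
Stability follows from (B3). In the nilpotent case we may replace $N$ by $NZ(G)$. Then (B3) gives $|N|\le|R|\,|O_{p'}(Z(G))|$, so $N=R\times O_{p'}(Z(G))$. This applies to $O_{p'}(G)$, and the kernel of its action on $kGe$ can be factored out.
\end{proof}

Thus a component $L$ of a minimal pair has a unique block $f$ with $ef=e$, which we call \emph{the block of $L$}. It has defect group $D\cap L$. It is not nilpotent, for otherwise the block of the normal closure of $L$ would be nilpotent.

\section{Extending bimodules with endo-permutation sources}\label{sec:ext}

The first lemma recognises Rickard's endo-split resolutions. It rests on a splitting criterion of Bouc \cite{Bo}; see also Miller \cite{Mi}.

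\begin{lem}\label{lem:split}
Let $C$ be a bounded complex of $p$-permutation modules for a finite group $\Gamma$. Assume that, for every $p$-subgroup $R$, the cohomology of $\Br_R(C)$ lies in at most one degree. Then $\End_k(H^*(C))$ is a $p$-permutation module.
\end{lem}

\begin{proof}
Remove the contractible summands from $C\otimes_kC^*$, and call the result $C'$. This complex is self-dual, and each $\Br_R(C')$ has its cohomology in degree $0$. Suppose that the last non-zero term of $C'$ has positive degree. The differential into it is surjective on all Brauer quotients, hence on all $R$-fixed points, by induction on $|R|$. So every morphism from a module $k[\Gamma/R]$ to that term lifts. The differential therefore splits, a contradiction. Hence $C'$ is concentrated in degree $0$, where it is $\End_k(H^*(C))$.
\end{proof}

\begin{lem}\label{lem:extend}
Let a finite group $A$ act on a finite group $N$. Let $A_0\trianglelefteq A$, and let $A_p/A_0$ be a Sylow $p$-subgroup of $A/A_0$. Let $M$ be a $k(N\rtimes A_p)$-module such that $\End_{N\rtimes A_0}(M)$ is commutative and local. Assume that, for every $a\in A$, the modules $M$ and ${}^aM$ are isomorphic over $N\rtimes(A_p\cap{}^aA_p)$. Then $M$ extends to $N\rtimes A'$, where $A'$ is a central extension of $A$ by a finite group of scalars, split over $A_p$.
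\end{lem}

\begin{proof}
Consider the pairs $(a,t)\in A\times GL(M)$ such that conjugation by $t$ induces $a$ on the operators of $N\rtimes A_0$. Modulo $A_0\times k^\times$, they form an extension of $A/A_0$ by $U=1+J(\End_{N\rtimes A_0}(M))$, an abelian group of $p$-power exponent. The action of $A_p$ gives a section $\sigma$ over $A_p/A_0$. Restriction to a Sylow subgroup is injective on $H^2(A/A_0,U)$, so there is a global section. Its difference with $\sigma$ is a class in $H^1(A_p/A_0,U)$, and the last hypothesis says that this class is stable. By the stable element theorem, we can modify the global section so that it extends $\sigma$. This gives a projective representation. Its cocycle takes values in a finite group, since $k^\times$ is a torsion group.
\end{proof}

We now pass from a normal subgroup to the whole group, in the manner of Marcus \cite{Mar}. Let $e$ be a block of $G$ that covers a $G$-stable block $f$ of $N\trianglelefteq G$. Let $\hat N\to N$ be a central extension to which the action of $G$ lifts, with $N$ acting by conjugation. Let $A'$ be a central $p'$-extension of a subgroup $A$ of $\Aut(\hat N)$, and form the fibre products
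\[
G_1=G\times_{\Aut(\hat N)}A',\qquad N_1=\hat N\times_{\Aut(\hat N)}A'.
\]
A $k(\hat N\rtimes A')$-module $M$ is a $(k\hat N,kN_1)$-bimodule through $v\cdot(n,a)=na^{-1}v$.

\begin{lem}\label{lem:descent}
With these notations, assume that
\begin{enumerate}[(i)]
\item the image of $G_1$ in $G$ is a proper subgroup that supplements $N$;
\item $M$ is a progenerator for a sum of blocks of $k\hat N$, one of which dominates $f$, and the right action identifies $\End_{\hat N}(M)^\op$ with a sum of blocks of $kN_1$;
\item $\End_k(M)$ is a $p$-permutation $k(\hat N\rtimes A')$-module.
\end{enumerate}
Then $e$ is basically equivalent to a block of $G_1$, and $(G,e)$ is not minimal.
\end{lem}

\begin{proof}
Set $\bar M=kNf\otimes_{k\hat N}M$ and $X=kG\otimes_{kN}\bar M$. Let $G_1$ act on the right by $(x\otimes v)(g,a)=xg\otimes a^{-1}v$. The module $X$ is a progenerator for $kGf$, and $\End_G(X)^\op$ is graded by $G/N$. The kernel of $\hat N\to N$ acts in the same way on both sides of the projective module $M$. So the identity component $\End_N(\bar M)^\op$ is a sum of blocks of $\ker(G_1\to G/N)$. The group $G_1$ provides a unit in every degree. Hence $\End_G(X)^\op$ is a sum of blocks of $kG_1$, and $eX$ induces a Morita equivalence between $e$ and one of them.

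By (iii), an indecomposable summand of $M$ has an endo-permutation source $V$. Its vertex $R$ meets $\hat N$ trivially, because $M$ is a summand of $M\otimes\End_k(M)$ and the $p$-permutation module $\End_k(M)$ is projective over $\hat N$. So $kN\otimes_{k\hat N}M$ is a summand of a sum of modules $\Ind_R^{N\rtimes A''}V$, after restriction to the image $A''$ of $G_1$ in $A'$. Having endo-permutation sources is preserved by restriction along group morphisms, by induction and by direct summands. As $X=\Ind_{N\rtimes G_1}^{G\times G_1}\bar M$, the equivalence is basic. Finally, the inverse image of $O_{p'}(Z(G))$ is central in $G_1$, so $m(G_1)<m(G)$.
\end{proof}

\begin{lem}\label{lem:cyclic}
Let $L$ be a component of a minimal pair. Assume that its block $f$ has a defect group $R$ of order $p$, and that $\Out(L)_f$ is a $p'$-group. Then the simple $kLf$-modules are not all conjugate under $\Aut(L)_f$.
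\end{lem}

\begin{proof}
Suppose that they are. Let $f_K$ be the Brauer correspondent of $f$ in $K=N_L(R)$. The non-projective indecomposable summand $M_0$ of the bimodule $fkLf_K$ induces a stable equivalence. The Brauer tree of $f$ is edge-transitive, so it is a star, and every edge ends at a non-exceptional leaf. The Green correspondents of the simple modules therefore have length $1$ or $p-1$, and this length is the same for all of them. So either $M_0$ or its Heller translate sends simple modules to simple modules. Call it $M$. It induces a Morita equivalence by Linckelmann's theorem \cite[\S4.14]{Li}, and $\End_k(M)$ is a $p$-permutation module.

Let $A_L$ be the stabiliser of $(R,f)$ in $\Aut(L)$. Its subgroup $A_0=K/Z(L)$ has $p'$-index, and $M$ is an $A_L$-stable module for $L\rtimes A_0$. By Lemma \ref{lem:extend}, it extends projectively to $L\rtimes A_L$. If $L$ has $n$ conjugates in $G$, then Lemma \ref{lem:descent} applies to $\hat N=L^n$, $A=A_L\wr S_n$ and $M^{\otimes n}$. This contradicts minimality.
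\end{proof}

\section{Removing the non-isolated components}\label{sec:jordan}

Let $\bH$ be a connected reductive group of characteristic $r\ne p$, with a Steinberg endomorphism $F$. An \emph{automorphism of $(\bH,F)$} is an automorphism of the algebraic group that commutes with $F$. A semisimple $p'$-element $s$ of $\bH^{*F}$ defines a central idempotent $e_s^\bH$ of $k\bH^F$, whose blocks form the \emph{series} of $s$. We also describe $s$ by a dual pair $(\bT,\theta)$, and regard $\theta$ as a character of the cocharacter group $Y(\bT)$. Let $\Phi$ be the root system, and set
\[
\Psi=\{\alpha\in\Phi\ ;\ \theta(\alpha^\vee)=1\}.
\]
The series and its blocks are \emph{isolated} if $\Psi$ spans $\QQ\Phi$. This section proves the following.

\begin{thm}\label{thm:isolated}
Let $L$ be a component of a minimal pair $(G,e)$. Assume that $L$ is a quotient of $\bG^F$, with $\bG$ simple and simply connected of characteristic $r\neq p$. Then the block of $L$ is dominated by an isolated block of $\bG^F$.
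\end{thm}

Let $\bL\ge\bT$ be an $F$-stable Levi subgroup whose roots include $\Psi$. For a parabolic subgroup $\bP$ with Levi complement $\bL$, let $Y_\bP$ be the Deligne--Lusztig variety, and set $M_\bP=H_c^*(Y_\bP,k)e_s^\bL$. We use the following results.

\begin{enumerate}[({D}1)]
\item The bimodule $M_\bP$ is concentrated in degree $\dim Y_\bP$. If $C_{\bH^*}(s)\le\bL^*$, it induces a Morita equivalence between $k\bH^Fe_s^\bH$ and $k\bL^Fe_s^\bL$ \cite[\S11]{BR}.
\item For a second choice $\bP'$, there is an isomorphism $M_\bP\simeq M_{\bP'}$ \cite[Theorem 7.2]{BDR}. It is composed of restriction maps, trace maps of affine fibrations and a shift, between varieties built from $\bP$, $\bP'$ and $F$. Hence it commutes with the automorphisms of $(\bH,F)$ that stabilise $\bL$, $\bP$, $\bP'$ and $e_s^\bL$ (compare \cite{Ru}).
\item Let $B$ be a finite group of automorphisms of $(\bH,F)$ that stabilises $\bL$, $\bP$ and $e_s^\bL$. A $p$-subgroup of $\bH^F\rtimes B$ with a fixed point on $Y_\bP$ is conjugate to a subgroup $Q$ of $B$. The variety $Y_\bP^Q$ is a disjoint union of copies of the Deligne--Lusztig variety of $(\bP^Q)^\circ$ in $(\bH^Q)^\circ$. The idempotent $\br_Q(e_s^\bL)$ is a sum of series idempotents of $(\bL^Q)^\circ$, and for each of them the set $\Psi$ formed in $(\bH^Q)^\circ$ consists of roots of $(\bL^Q)^\circ$. This is \cite[\S3.A and \S4]{BDR}, applied to $\bH\rtimes B$.
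\end{enumerate}

\begin{lem}\label{lem:source}
With $B$ as in \textup{(D3)}, $\End_k(M_\bP)$ is a $p$-permutation module for $\bH^F\rtimes B$.
\end{lem}

\begin{proof}
Rickard's complex $C=G\Gamma_c(Y_\bP,k)$ consists of $p$-permutation modules, and $\Br_R(C)$ computes the cohomology of $Y_\bP^R$ \cite{Ri}. By (D3) and (D1), the cohomology of $\Br_R(Ce_s^\bL)$ is zero or lies in degree $\dim Y^R_\bP$. Now apply Lemma \ref{lem:split}.
\end{proof}

We turn to the situation of Theorem \ref{thm:isolated}. Let $N$ be the product of the $n$ conjugates of $L$, and set $\hat N=(\bG^F)^n$. The action of $G$ on $N$ lifts uniquely to $\hat N$.

\begin{lem}\label{lem:weil}
We may write $\hat N=\bH^F$, with $\bH$ semisimple and simply connected, in such a way that the action of $\Aut(\hat N)$ extends to an action on $(\bH,F)$.
\end{lem}

\begin{proof}
As $\Aut(\hat N)=\Aut(\bG^F)\wr S_n$, we may take $n=1$. Write $F=\gamma\phi^m$, where $\gamma$ is a pinned graph automorphism and $\phi$ is the standard Frobenius over $\mathbb F_r$, or the exceptional isogeny if there is one. Let $\Gamma$ be the group of pinned graph automorphisms that commute with $\gamma$. Then
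\[
\Aut(\bG^F)=\bG_\ad^F\rtimes\bigl((\Gamma\times\langle\phi\rangle)/\langle\gamma\phi^m\rangle\bigr)
\]
by \cite[\S2.5]{GLS}. On $\bH=\bG^m$, define $\sigma(g_1,\dots,g_m)=(\gamma g_m,g_1,\dots,g_{m-1})$, and take $\sigma\phi$ as Steinberg endomorphism. The first projection identifies its fixed points with $\bG^F$, and $\sigma$ acts on them as $\phi^{-1}$. Since $\sigma^m=\gamma$, the group $\bH_\ad^{\sigma\phi}\rtimes\langle\Gamma,\sigma\rangle$ maps isomorphically onto $\Aut(\bG^F)$.
\end{proof}

This restriction of scalars preserves series and the property of being isolated. Let $s$ label the block $\hat f$ of $\hat N$ that dominates the block of $N$. From now on, $\bL$ is the Levi subgroup with root system $\Phi\cap\QQ\Psi$. The pair $(\bL,e_s^\bL)$ is determined by $\hat f$ up to $\hat N$-conjugacy. Set
\[
A_0=(\bL/Z(\bH))^F\le\Aut(\hat N),\qquad W=N_{\hat N}(\bL,e_s^\bL)/\bL^F.
\]
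Choose a representative $n$ of each element of $W$. By (D2), there is $t_n\in GL(M_\bP)$ that acts on the operators of $\hat N\rtimes A_0$ as the automorphism induced by $n$. For any such choice, $\rho_n=nt_n^{-1}$ commutes with $\hat N$.

\begin{lem}\label{lem:end}
The group $W$ is abelian, $M_\bP$ is a progenerator for $k\hat Ne_s^\bH$, and
\[
\End_{\hat N\rtimes A_0}(M_\bP)=(k\bL^Fe_s^\bL)^{A_0},\qquad
\End_{\hat N}(M_\bP)^\op=\bigoplus_{n\in W}k\bL^Fe_s^\bL\,\rho_n.
\]
\end{lem}

\begin{proof}
As in \cite[\S7]{BDR}, we use a regular embedding $\bH\le\tilde\bH$. Set $\tilde\bL=\bL Z(\tilde\bH)$. The group $\tilde\bL^F$ induces $A_0$, and $\tilde M=k\tilde\bH^F\otimes_{k\hat N}M_\bP$ is the corresponding bimodule for $\tilde\bH$. We have $e_s^\bL=\sum e_{\tilde s}^{\tilde\bL}$, summed over the classes of $p'$-lifts $\tilde s$ of $s$.

The centraliser of $\tilde s$ is connected, and $\tilde\bL^*$ is the least Levi subgroup that contains it. So two of these classes fuse in $\tilde\bH^{*F}$ exactly when an element of $W$ carries one to the other, and that element is unique. This free action of $W$ commutes with the transitive action of the abelian group of $p'$-characters of $\tilde\bH^F/\hat N$. Hence $W$ is abelian.

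By (D1), each $\tilde Me_{\tilde s}^{\tilde\bL}$ induces a Morita equivalence between the series of $\tilde s$ in $\tilde\bH^F$ and in $\tilde\bL^F$. This gives the progenerator property, and shows that the bimodule endomorphisms of $\tilde M$ form $Z(k\tilde\bL^Fe_s^\bL)$. The extension of $\rho_n$ to $\tilde M$ satisfies $\rho_n(vl)=\rho_n(v)n^{-1}ln$ for $l\in\tilde\bL^F$. So it permutes the summands $\tilde Me_{\tilde s}^{\tilde\bL}$ as $n$ does, and
\[
\End_{\tilde\bH^F}(\tilde M)^\op=\bigoplus_{n\in W}k\tilde\bL^Fe_s^\bL\,\rho_n.
\]
Both formulas follow by taking identity components for the grading by $\tilde\bH^F/\hat N$.
\end{proof}

\begin{lem}\label{lem:parabolic}
Let $B\le\Aut(\hat N)$ stabilise $(\bL,e_s^\bL)$ and contain $A_0$ with $p$-power index. Then $B$ stabilises a parabolic subgroup with Levi complement $\bL$.
\end{lem}

\begin{proof}
After composition with an inner automorphism of $\bL$, any element of $B$ normalises $\bT$ and fixes the character $\theta$ of $Y(\bT)$. So the action of $B$ on $Y(Z(\bL)^\circ)$ is induced by a $p$-group $\Pi$ of automorphisms of the root datum that fix $\theta$. Let $\Phi_1$ be the system of roots that vanish on $Y(Z(\bL)^\circ)^\Pi$. It is enough to prove $\Phi_1\subseteq\QQ\Psi$, since a generic $\Pi$-fixed cocharacter then defines the required parabolic subgroup.

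The order of $\theta$ is prime to $p$. By averaging, we can lift $\theta$, viewed in $\Hom(Y(\bT),\QQ/\ZZ)$, to a $\Pi$-fixed element $x\in\Hom(Y(\bT),\ZZ_{(p)})$. Regard $x$ as a point of the dual of $\mathbb R\Phi_1^\vee$, divided into facets by the hyperplanes on which a coroot is integral. The facet of $x$ is bounded and $\Pi$-stable. Its direction is the annihilator of $\Psi^\vee$, which contains no non-zero $\Pi$-fixed vector by the definition of $\Phi_1$. Hence $x=|\Pi|^{-1}\sum_{\pi\in\Pi}\pi v$ for any vertex $v$ of the facet.

Suppose that $x\ne v$. In an alcove whose closure contains the facet, choose a simple affine root $a$ with $a(v)=0\ne a(x)$. On the vertices of the alcove, $a$ takes only the values $0$ and $1/h$, for some integer $h$. So $ha(x)=j/|\Pi|$ with $0<j<|\Pi|$, which contradicts $a(x)\in\ZZ_{(p)}$. Thus the facet is a point, that is, $\Phi_1\subseteq\QQ\Psi$.
\end{proof}

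\begin{proof}[Proof of Theorem \ref{thm:isolated}]
Suppose that $\bL\ne\bH$. Choose a primitive idempotent $\epsilon$ of the commutative algebra $(k\bL^Fe_s^\bL)^{A_0}$ with $\hat fM_\bP\epsilon\ne0$. By (D2), this condition does not depend on $\bP$. By Lemma \ref{lem:end}, it determines $\epsilon$ up to $W$-conjugacy, and $M_\bP\epsilon$ is a progenerator for a sum of blocks.

Let $A$ be the stabiliser of $(\bL,\epsilon)$ in $\Aut(\hat N)$. Its inverse image in $G$ supplements $N$, by the Frattini argument. It does not contain $N$, because $\hat N$ is perfect, $W$ is abelian and $\bL^F\neq\hat N$. Let $A_p/A_0$ be a Sylow $p$-subgroup of $A/A_0$. By Lemma \ref{lem:parabolic}, we may take $\bP$ to be $A_p$-stable. Then $M=M_\bP\epsilon$ is a module for $\hat N\rtimes A_p$, and ${}^aM=M_{a(\bP)}\epsilon$ for $a\in A$. By (D2) and Lemma \ref{lem:end}, we may extend $M$ to $\hat N\rtimes A'$ as in Lemma \ref{lem:extend}. We take the operators $t_n$ that stabilise $\epsilon$ from this extension. Lemmas \ref{lem:end} and \ref{lem:source} then give conditions (ii) and (iii) of Lemma \ref{lem:descent}, contrary to minimality.
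\end{proof}

\section{Understanding the fusion in a component}\label{sec:fusion}

In Sections \ref{sec:fusion} to \ref{sec:rest}, the pair $(G,e)$ is minimal, and $z\in Z(\cF)$ satisfies $z^p\in Z(G)$. \emph{We assume that $z$ does not centralise some component $L$, and we work towards a contradiction.}

Let $f$ be the block of $L$. Set $S=L/Z(L)$ and $D_L=D\cap L$, and let $\bar D\neq1$ be the image of $D_L$ in $S$. Since $z$ centralises $D_L$, it normalises $L$. It induces an automorphism of order $p$. The idempotent $f$ is a block of $H=L\langle z\rangle$, with defect group $D_H=D_L\langle z\rangle$. If $z$ induces an inner automorphism, let $x\in L$ be a $p$-element that induces it. Then $\br_{D_L\langle x\rangle}(f)\ne0$, so $x\in Z(D_L)$.

Choose a maximal $f$-subpair $(D_H,f_{D_H})$ with $e_{D_H}f_{D_H}\ne0$, and let $\cF_H$ be its fusion system. Each $f_Q$, for $Q\le D_H$, is a block of $C_L(Q)$ as well as of $C_H(Q)$. We have $e_Qf_Q\ne0$, by descending induction: if $Q\trianglelefteq R\le D_H$, then $\br_R(e_Qf_Q)e_Rf_R=e_Rf_R$.

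The system $\cF_H$ need not be contained in $\cF$. We measure the difference with Dade's theory of block extensions \cite{Da}.

\begin{lem}\label{lem:twist}
Let $Q\le D_H$ satisfy $Q\cap L\not\le Z(L)$. There are a subgroup $X$ of $C_G(Q)$ and a morphism
\[
\tau_Q:N_L(Q,f_Q)/C_L(Q)\to\Hom(X,k^\times)
\]
with the following properties.
\begin{enumerate}[(i)]
\item We have $\tau_Q(n)(c)=1$ if $c$ centralises $n$ and $C_L(Q)$. Each $\tau_Q(n)$ factors through the image of $X$ in $\Out(L)_f$.
\item The kernel of $\tau_Q$ fixes $z$ if $z\in Q$, and fixes $xZ(L)$ if $x\in Q$.
\item Assume that $Z(L)_p\le Q\le L$, with $Q/Z(L)_p$ abelian. Let $QC_L(Q)\le M\le L$. Assume that $(Q,f_Q)$ is a maximal subpair of a block $v$ of $M$, and that $\tau_Q$ is injective on its inertial quotient $E$, which is cyclic. Then there is a $p'$-element $c\in X$, trivial if $E=1$, with the following property. If $c$ normalises $M$, then it permutes the simple modules of $v$ transitively, and all the $\langle c\rangle$-orbit sums of irreducible characters of $v$ that are trivial on $Z(L)_p$ agree on $p'$-elements.
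\end{enumerate}
\end{lem}

\begin{proof}
The group $C_G(Q)$ normalises $L$. Hence $K=C_L(Q)$ is normal in it, and $[N_L(Q),C_G(Q)]\le K$. Let $C$ be the stabiliser of $f_Q$ in $C_G(Q)$. The algebra $(kCf_Q)^K$ is graded by $C/K$, with local identity component. Its homogeneous non-units span a nilpotent ideal, and the quotient is a twisted group algebra of a subgroup $X/K$. An element $n\in N_L(Q,f_Q)$ preserves each component, so it acts on the quotient by a linear character $\tau_Q(n)$.

The first assertion of (i) follows by considering the unit $cf_Q$. Let $c\in X$ be a $p'$-element that induces an inner automorphism of $L$. Write $c=lc'$, with $p'$-elements $l\in L$ and $c'\in C_G(L)$. Then $l$ centralises $Q$ modulo $Z(L)$, and $Z(L)$ is central in $H$. By coprimality $l$ centralises $Q$, so $\tau_Q(n)(c)=1$. This proves (i).

The blocks of $C$ that cover $f_Q$ lie in $(kCf_Q)^K$, and have distinct images in the quotient. So an element $n$ of $\ker\tau_Q$ fixes them, and therefore fixes $e_Q$. Thus $n\in C_G(Q)C_G(z)$, which gives (ii).

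For (iii), choose a $p'$-element $c\in X$ such that $n\mapsto\tau_Q(n)(c)$ is injective on $E$. The part of the twisted group algebra over $K\langle c\rangle/K$ is commutative and semisimple, and $E$ permutes its primitive idempotents freely. These correspond to the blocks of $K\langle c\rangle$ that cover $f_Q$. So a block of $M\langle c\rangle$ that covers $v$ has defect group $Q$ and trivial inertial quotient. Modulo $Z(L)_p$, it is a nilpotent block with abelian defect group. All the irreducible characters of such a block reduce to its only simple module, and Clifford's theorem gives the result.
\end{proof}

Notice that $\ker\tau_Q$ contains all $p$-elements. It contains all squares if $\Out(L)_f$ has exponent at most $2$. It is the whole group if no outer $p'$-automorphism of $L$ centralises $Q\cap L$.

\begin{lem}\label{lem:principal}
The block $f$ is not principal, and $S$ is not a simple group $\bG^F/Z(\bG^F)$ of characteristic $p$.
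\end{lem}

\begin{proof}
Suppose that $f$ is principal, and let $Q$ be $\cF_H$-centric. Then $z\in Q$ and $Q\cap L\not\le Z(L)$. The block $e_Q$ covers the principal block of $C_L(Q)$, so it has a simple module on which $C_L(Q)$ acts trivially. The group $N_H(Q)$ fixes this module. Hence it fixes $e_Q$ and centralises $z$. By the $Z_p^*$-theorem, $[L,z]\le O_{p'}(H)\le Z(L)$. So $z$ centralises the perfect group $L$, a contradiction.

In characteristic $p$, a block of non-central defect has full defect, by Humphreys' theorem. So $\bar D$ is a Sylow subgroup. Let $U$ be the unipotent radical of a proper parabolic subgroup that contains $\bar D$. We have $C_{\Aut(S)}(U)\le U$ \cite[2.6.5 and 3.1.4]{GLS}. Thus $z$ is inner, and $x$ lies in the subgroup $Q$ of $D_L$ above $U$. Moreover, $N_L(Q)$ fixes $f_Q$, and $\tau_Q$ is trivial. So all these parabolic subgroups centralise $xZ(L)$. In rank at least $2$ they generate $S$. In rank $1$, a Cartan subgroup has no fixed point on $Z(\bar D)\setminus\{1\}$. Both cases are absurd.
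\end{proof}

\section{Components of Lie type}\label{sec:lie}

Suppose that $L$ is a quotient of $\hat L=\bG^F$, with $\bG$ simple and simply connected of characteristic $r\ne p$, and with parameter $q$. By Theorem \ref{thm:isolated} and Lemma \ref{lem:principal}, the block $f$ comes from a non-principal block $\hat f$ of non-central defect, in an isolated series $s$. Let $d$ be the order of $q$ modulo $p$, or modulo $4$ if $p=2$.

The classification of these blocks provides a proper $d$-split Levi subgroup $\bK$ and a character $\lambda\in\mathcal E(\bK^F,s)$, in a block $u$, with the following properties. Here $\hat Q=Z(\bK)^F_p$.
\begin{enumerate}[({J}1)]
\item We have $\bK=C^\circ_\bG(\hat Q)$ and $\bK^F=C_{\hat L}(\hat Q)$, and $(\hat Q,u)$ is an $\hat f$-subpair.
\item For odd $p$, the block $u$ has defect group $\hat Q$. The groups $\bK^*$ and $\bK_s=C^\circ_{\bK^*}(s)$ have the same maximal central $\Phi_d$-torus, and a unipotent Jordan correspondent $\lambda_s$ of $\lambda$ is $d$-cuspidal.
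\end{enumerate}
See \cite[\S4]{CE99} and \cite{KM15} for good primes, and \cite{En}, \cite[Theorem 1.2]{KM13}, \cite{KM23}, \cite{DM} for bad primes. For the Suzuki and Ree groups, such blocks occur only when $p\ge5$. The same description then holds, with $\Phi_d$ read as the appropriate cyclotomic factor over $\QQ(\sqrt r)$ \cite{BMM,Mal}.

Let $\bS$ be the maximal central $\Phi_d$-torus of $\bK$, and let $Q$ be the image of $\hat Q$ in $L$. After conjugation, $(\hat Q,u)$ maps to a fully normalised subpair of $(D_L,f_{D_L})$.

By \cite[4.9.1]{GLS}, an automorphism of order $p$ is inner-diagonal, a graph automorphism, or \emph{of field type}. The last term means that a generator of the group it spans is induced by a Steinberg endomorphism $F_0$ with $F_0^p=F$.

\begin{lem}\label{lem:field}
If $z$ is of field type, then it does not centralise $\hat Q$. If moreover $p=2$ and $\bG$ has type $E_7$, then $\dim Z(\bK)=1$.
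\end{lem}

\begin{proof}
The endomorphism $F_0$ stabilises $\hat Q$, hence $\bK$ and $\mathbf Z=Z(\bK)^\circ$. The index $|\mathbf Z^F:\mathbf Z^{F_0}|$ is, up to sign, the determinant of $1+F_0+\dots+F_0^{p-1}$ on $Y(\mathbf Z)$. Modulo $p$, this operator is $(F_0-1)^{p-1}$, and $F-1$ is $(F_0-1)^p$. As $p$ divides $|\mathbf Z^F|$, it divides the index. In the second case, $F_0$ has eigenvalues $\pm\sqrt q$, so the index is divisible by $2^{\dim\mathbf Z}$. But $z$ centralises $\hat Q$ modulo a central subgroup of order $2$.
\end{proof}

For an irreducible character $\chi$ of a finite reductive group, let $\delta(\chi)$ be the degree of its Alvis--Curtis dual divided by $\chi(1)$, taken positive. The dual degree is a linear function of the values of $\chi$ on unipotent elements. We use $\delta$ to separate orbits of characters; related invariants serve this purpose in \cite{MNS}.

\begin{lem}\label{lem:delta}
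Let $p$ be odd. Let $\bM$ be minimal among the $d$-split Levi subgroups that properly contain $\bK$, and assume that $\bM_s=C^\circ_{\bM^*}(s)$ differs from $\bK_s$. Then $\delta$ is not constant on the constituents of $R_\bK^\bM\lambda$.
\end{lem}

\begin{proof}
The relative Weyl group of $(\bK_s,\lambda_s)$ in $\bM_s$ is cyclic, of order $m$ with $1<m<p$, and $R_{\bK_s}^{\bM_s}\lambda_s=\sum_{j=1}^m\varepsilon_j\rho_j$ with signs $\varepsilon_j$ \cite[Theorem 3.2]{BMM}. The degree of this sum, divided by $\varepsilon_j\rho_j(1)$, is a Schur element of the associated cyclotomic Hecke algebra, and is congruent to $m$ modulo $p$ (\cite{BM}, \cite[\S4.6]{GM}). So no non-empty partial sum has degree zero.

For a unipotent character, $\delta=q^{\nu-a-A}$, where $\nu$ is the number of positive roots, and $a$ and $A$ are the valuation and the degree of the generic degree. Thus $\delta$ is constant on families. Up to normalisation, the numbers $a+A$ of the $\rho_j$ are the exponents of $q$ in the parameters of the Hecke algebra. The lists of parameters in the same references show that they are not all equal.

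For a virtual character $\psi$, let $\psi_t$ be the part on which $\delta=t$. We have shown that $(R_{\bK_s}^{\bM_s}\lambda_s)_t(1)\ne0$ for at least two values of $t$. The number $\psi_t(1)$ depends only on the uniform projection of $\psi$, since that projection respects families. Lusztig induction and Jordan decomposition commute with uniform projection, and Jordan decomposition preserves $\delta$. So the same conclusion holds for the Lusztig induction of a character above $\lambda$ in a regular embedding. Its restriction to $\bM^F$ is a sum of conjugates of $R_\bK^\bM\lambda$, and restriction preserves $\delta$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:lieodd}
In the situation of this section, $p$ is not odd.
\end{lem}

\begin{proof}
Suppose that $p$ is odd.

\emph{Step 1: an automorphism of $L$ that centralises $Q$ centralises $\hat Q$.} This is clear unless $p$ divides $|Z(\hat L)|$. In type $A$, the block would then be principal. So $p=3$ and $\hat L=E_6^\varepsilon(q)$, with $3\mid q-\varepsilon$. There are two cases \cite{En,KM13}. Either $s=1$, $\bK$ has type $D_4$, and the relative Weyl group $W$ is $S_3$; or $\Psi$ has type $A_5A_1$, $\bK$ is a torus, and $W=S_6\times S_2$. In both cases $\hat Q=\bS^F_3$, and we may assume that $L$ is simple.

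An automorphism that centralises $Q$ acts on $Y=Y(\bS)$ as a power of $r$ times a map of finite order. If $9\mid q-\varepsilon$, it is trivial on $Y/3Y$, so it is a scalar by Minkowski's lemma. Since $Q$ and $\hat Q$ have the same exponent, it centralises $\hat Q$. If $9\nmid q-\varepsilon$ and $\bK$ is a torus, it acts on $\hat Q$ through $\pm W(E_6)$, which is faithful on $Q\simeq3^5$.

The remaining case does not occur. There $q$ is not a cube and $D_L\simeq3^2$. The defect group in $\bG^F_\ad$ is non-abelian, so $z$ is inner. The inertial quotient of $f$ contains $-1$, induced by a reflection of $W$, and is normalised by a transvection. So it is $\{\pm1\}$ or $Q_8$. As $-1$ moves $x$, it is not in $\ker\tau_{D_L}$. This excludes $Q_8$, and Lemma \ref{lem:twist}(iii) applies with $M=L$. But the three unipotent characters of $f$ are fixed by all automorphisms and have different degrees.

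\emph{Step 2: $z$ is inner-diagonal.} Field type is excluded by Step 1 and Lemma \ref{lem:field}. A graph automorphism requires $p=3$ and $\hat L=D_4(q)$ or ${}^3D_4(q)$; then $\Psi$ has type $A_1^4$. As $z$ fixes the $3$-torsion of $\bS$, it centralises $\bS$ by Minkowski's lemma.

In $D_4(q)$, the rational classes of such elements $s$ are indexed by a four-group whose involutions are permuted by triality. So $s$ lies in the split class, and $\bS$ is a maximal torus. No graph automorphism centralises one. In ${}^3D_4(q)$, the group $\bK$ is a torus on which $F=\pm q\gamma$, where $\gamma$ has order $3$ and fixes $\bS$. Then $z$ acts on $\bK$ as $\gamma^{\pm1}$. So it does not fix an element of $\bK^F$ of order $(q^3\mp1)_3$, a contradiction.

\emph{Step 3: $z$ is induced by an element $x\in Q$.} If $p\nmid|Z(\hat L)|$, then $z$ is inner, and $x\in C_{D_L}(Q)=Q$ by (J2). In the two cases of Step 1, the automorphism $z$ lies in $(\bK/Z(\bG))^F$. Since $\br_{\langle z\rangle}(u)\neq0$ and $\lambda$ has defect zero on $[\bK,\bK]^F$, it lies in the central torus. It is fixed by a Sylow $3$-subgroup of $W$.

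Over $\ZZ_3$, the cocharacter lattices of this torus and of $\bS$ are the weight and root lattices of $A_2$, or of $A_5A_1$. Consider a weight in $\ZZ_3^n/\ZZ_3(1,\dots,1)$, with $n=3$ or $6$, that is fixed modulo $3$ by a product of $n/3$ disjoint $3$-cycles. Its coordinates on each cycle form an arithmetic progression modulo $3$. So their sum is divisible by $3$, and the weight lies in the root lattice. This proves Step 3.

\emph{Step 4: $x$ is central.} Lift $x$ to $\hat Q$. Choose $(\bT,\theta)$ in $\bK$, in the series of $\lambda$, and let $\alpha\in\Psi$. We claim that $\alpha(x)=1$. This is clear if $\alpha$ is a root of $\bK$. Otherwise, let $\bS_\alpha$ be the largest $F$-stable subtorus of $\bS$ in $\ker\alpha$. The group $\bM=C_\bG(\bS_\alpha)$ satisfies the hypotheses of Lemma \ref{lem:delta}. The group $E=N_{\bM^F}(\bK,u)/\bK^F$ acts faithfully on the minimal $\Phi_d$-torus $\bS/\bS_\alpha$, so it is cyclic of order prime to $p$. Thus $(\hat Q,u)$ is a maximal subpair of a block $v$ of $\bM^F$.

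The group $\hat Q/Z(\bM)^F_p$ is cyclic. This is immediate for ${}^3D_4(q)$ with $p=3$, and for the Ree groups. In the other cases $\hat Q\le\bS$. Indeed, $(F/q)^d$ centralises $Y(\bS)$, so it acts on $Y(Z(\bK)^\circ)$ through a diagram symmetry of order prime to $p$. A generator $y$ of the cyclic quotient satisfies $C^\circ_\bM(y)=\bK$. By the compatibility of Lusztig restriction with generalised decomposition maps \cite[Theorem 21.4]{CE04} and Brauer's second main theorem, the constituents of $R_\bK^\bM\lambda$ lie in $v$.

If $\ker\tau_Q$ meets $E$ non-trivially, then $x\in Z(\bM)$ by Lemma \ref{lem:twist}(ii), and the claim follows. Otherwise, take $c$ as in Lemma \ref{lem:twist}(iii). It normalises $\bK$ and commutes with $E$. If $E\ne1$, it therefore normalises $\bS_\alpha=(\bS^E)^\circ$; so in all cases it normalises $\bM$. It preserves $\delta$, and the orbit sums of the constituents of $R_\bK^\bM\lambda$ agree on unipotent elements. Hence $\delta$ is constant on these constituents, contrary to Lemma \ref{lem:delta}.

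The claim is proven. As $s$ is an isolated $p'$-element and $p$ is odd, $\ZZ\Psi$ has finite index prime to $p$ in $\ZZ\Phi$. So every root is trivial on $x$, a contradiction.
\end{proof}

\begin{lem}\label{lem:lietwo}
The situation of this section does not occur.
\end{lem}

\begin{proof}
We have $p=2$. By \cite[Theorem 21.14]{CE04}, \cite{En} and \cite{KM13}, there are two possibilities. Either $s=1$, $\bG$ has type $E_7$ or $E_8$, and $\bK$ has type $E_6$; or $\Psi\subset\Phi$ is one of
\[
A_2\subset G_2,\quad A_2^2\subset F_4,\quad A_2^3\subset E_6,\quad A_5A_2\subset E_7,\quad A_8,\ A_4^2,\ E_6A_2\subset E_8.
\]
By Lemma \ref{lem:field}, $z$ is not of field type, except possibly when $s=1$ in $E_7$.

\emph{The unipotent blocks.} In $E_8$, the automorphism $z$ is inner and $u$ has defect group $\hat Q$, so $x\in Q$. The relative Weyl group $W(G_2)$ is generated by involutions and has no fixed point on $Q\setminus\{1\}$. This contradicts Lemma \ref{lem:twist}(ii).

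In $E_7$, the group $\bar D$ is dihedral, of index $2$ in a dihedral defect group of $\bG^F_\ad$ \cite{En}. So an inner-diagonal $z$ is inner. If $|\bar D|=4$, then $q$ is not a square, and the inertial quotient $C_3$ moves $xZ(L)$. Lemma \ref{lem:twist}(iii) then applies with $M=L$. But $f$ has two unipotent characters of different degrees, fixed by all automorphisms.

So $|\bar D|\ge8$. The block is not nilpotent, and a diagonal automorphism exchanges the two classes of four-subgroups $V$ of $\bar D$. Hence they both have automiser $S_3$, which is generated by involutions. This excludes an inner $z$. If $z$ is of field type, then $L$ is simple by Lemma \ref{lem:field}. By saturation, the involutions of $S_3$ extend to $2$-automorphisms of $V\langle z\rangle$ in $\cF_H$, and these fix $z$. So every $V$, and hence $D_L$, lies in the derived subgroup of $C_L(z)=E_7(\sqrt q)_\ad$. Now $D_L$ is a defect group of the block $f_{\langle z\rangle}$ of $C_L(z)$. This block contains a character labelled by a semisimple element of odd order, which remains irreducible on the derived subgroup, of index $2$. So its defect groups do not lie in that subgroup, a contradiction.

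\emph{The other blocks.} We use the following fact. If $\Psi$ has only classical components, then the $2$-blocks of a series are conjugate under diagonal automorphisms of odd order. Indeed, by (D1) in a regular embedding, this reduces to isolated series, where it is given by \cite[Theorem 21.14]{CE04} and the tables of \cite{En,KM13}. In a connected centraliser of a $2$-subgroup of $\bT$, such a series is therefore a single block, except in type $E_6$. There it consists of one or three blocks, permuted transitively by $(\bT/Z(\bG))^F$.

The automorphism $z$ is now algebraic, and $\bC=C_\bG(z)$ is connected. The block $f_{\langle z\rangle}$ lies above a block $v$ of $\bC^F$. By \cite[\S4]{BDR}, the series of $v$ is obtained by restriction from a $z$-stable pair $(\bT,\theta)$ in the series of $s$, where $\bT$ lies in a $z$-stable Borel subgroup.

Suppose that $z$ is a graph automorphism of $E_6$. It fixes $\theta$, so it exchanges two components of $\Psi=A_2^3$ and fixes the third. The centraliser attached to $v$ is then of type $A_2^2$. It is obtained from that of $s$ by replacing a factor $A_2^\pm(q)^2$ or $A_2(q^2)$ by a subgroup $A_2^\pm(q)$, of even index. By \cite[Lemma 2.6]{KM13} and the fact above, $v$ has smaller defect than $f$. But both have defect group $D_L$.

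So $z$ is inner-diagonal, and $\bT\le\bC$. As $\ZZ\Psi$ has odd index in $\ZZ\Phi$, it induces an involution on some $F$-simple factor of the adjoint group with root system $\Psi$. This factor is $PGL_n^\varepsilon(q')$, with $n\ge3$ and $q'$ a power of $q$, or $E_6^\varepsilon(q)$. Without changing the series of $v$, we may twist $\bT$ by the Weyl group of the roots of $\Psi$ that lie in $\bC$. We can thus arrange that an $F$-fixed involution $w$ of $W(\Psi)$ moves $z$. Indeed, the involution lies in a torus of type $(q'-\varepsilon)^{n-1}$ or $(q-\varepsilon)^6$, whose whole Weyl group is $F$-fixed, unless $n$ is even and $F$ exchanges its two eigenspaces. In that case we use the torus attached to $n/2$ disjoint transpositions, and we let $w$ be one of them.

Let $n\in\hat L$ represent $w$, and set $y=[z,n]\in\bT^F$ and $\bC'=C_\bC^\circ(y)$. We claim that the series of $(\bT,\theta)$ in $\bC'^F$ contains an $n$-stable block $v'$ with $\br_{\langle y\rangle}(v)v'\ne0$.

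First assume that the roots of $\Psi$ in $\bC$ form a classical system. Then a block $v'$ with $\br_{\langle y\rangle}(v)v'\ne0$ exists, by the fact above and the compatibility of series with the Brauer morphism. The element $n$ fixes $\theta$. It acts on the one or three blocks of the series as an involution that commutes with the diagonal action, so it fixes them.

Otherwise, $\Psi=E_6A_2$, and we may take $z$, $y$ and $n$ in the subgroup $A_2$. Then $\bC$ has type $E_7A_1$, and $\bC'$ is a Levi subgroup of type $E_6$. The characters of $\mathcal E(\bC'^F,s)$ are unipotent characters times an extension of $\theta$, and $n$ fixes them. Each character of $\mathcal E(\bC^F,s)$ is Lusztig induced from the Levi subgroup of type $E_6A_1$. The part of its Lusztig restriction to $\bC'$ in the series of $(\bT,\theta)$ is irreducible up to sign, as for the two unipotent characters of $A_1$. So $v'$ exists by \cite[Theorem 21.4]{CE04} and Brauer's second main theorem.

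Let $R\le H$ be generated by $z$ and the image of $y$. The image of $\bC'^F$ is normal of $2$-power index in $C_H(R)$. So $v'$ determines an $n$-stable subpair on $R$ that contains $(\langle z\rangle,f_{\langle z\rangle})$. Conjugate it into $(D_H,f_{D_H})$ by an element of $C_L(z)$. Then $n$ induces an involution of $R$ that moves $z$, contrary to Lemma \ref{lem:twist}(ii).
\end{proof}

\section{The remaining components}\label{sec:rest}

By the classification and the list of Schur multipliers \cite[\S6.1]{GLS}, we are left with the following groups. Either $S$ is alternating of degree at least $6$, sporadic, or the Tits group; or $L$ is an exceptional cover of one of
\begin{gather*}
L_3(4),\ U_4(3),\ U_6(2),\ Sp_6(2),\ O_7(3),\ O_8^+(2),\\
G_2(3),\ G_2(4),\ F_4(2),\ Sz(8),\ {}^2E_6(2),
\end{gather*}
and $p$ is not the defining characteristic. The group $Z(L)_{p'}$ acts on $f$ by a faithful character $\zeta$. It follows that $\Out(L)_f$ has exponent at most $2$. The facts on subgroups and conjugacy classes used below are taken from \cite{Atlas} and \cite[\S5.3]{GLS}.

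\begin{lem}\label{lem:restodd}
In the situation of this section, $p$ is not odd.
\end{lem}

\begin{proof}
Suppose that $p$ is odd. Then $z$ is inner. Let $\bar x\in Z(\bar D)$ be the image of $x$, and let $E$ be the inertial quotient of $f$. By Lemma \ref{lem:twist}, the squares in $E$ fix $\bar x$. The whole of $E$ does so if no outer automorphism centralises $D_L$.

\emph{Assume that $|\bar D|=p$.} Then $E$ is cyclic and non-trivial, and $\tau_{D_L}$ is injective on it. So an outer automorphism centralises $Z(L)_p$. This forces $Z(L)_p=1$: the outer automorphisms concerned invert the centres of the triple covers, except for $L_3(4)$, which has no $3$-block with $|\bar D|=3$. Now Lemmas \ref{lem:twist}(iii) and \ref{lem:cyclic} contradict each other. So $|\bar D|\ge p^2$.

\emph{Assume that $S$ is alternating.} Then $\bar D$ is a Sylow subgroup of $A_{pw}$, with $w\ge2$ (see \cite{Ca} for the spin blocks). The element $\bar x$ lies in the subgroup $\bar Q$ generated by $w$ disjoint $p$-cycles. Given two of these cycles, there is an even permutation of their supports that exchanges the two cyclic groups, and whose square raises both cycles to a power that is a primitive root modulo $p$. It centralises the alternating group on the points fixed by $\bar Q$, also in the double cover. So it fixes the block of the subpair on $\bar Q$. Its square must therefore fix $\bar x$, and this gives $\bar x=1$.

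For the other groups, set $K=C_S(\bar D)/Z(\bar D)$ and $A=N_S(\bar D)/\bar DC_S(\bar D)$. Then $E$ is the stabiliser in $A$ of a character of defect zero, above $\zeta$, of a central extension of $K$.

\emph{Assume that $K=1$.} Then $E=A$, so $\bar D$ is a Sylow subgroup, and $\zeta\neq1$ by Lemma \ref{lem:principal}. In these groups $\bar x$ is conjugate to a power $\bar x^i\neq\bar x$, and by Burnside's lemma this happens in $A$. So an outer automorphism centralises $\bar D$, and only $i\equiv\pm1$ can occur. For $p\ge5$, the second condition leaves $J_2$ and $G_2(4)$ with $p=5$, whose outer automorphisms fix no class of elements of order $5$. For $p=3$, the first condition leaves $L_3(4)$ and $G_2(4)$. For $L_3(4)$, we have $A=Q_8$, and a square inverts $\bar D$. For $G_2(4)$, the outer $3'$-automorphism that centralises $\bar D$ is a field automorphism, and $\bar x$ is inverted by an element of $N_{G_2(2)'}(\bar D)$. As $G_2(2)'$ is perfect, a lift of that element is fixed by the field automorphism. It lies in $\ker\tau_{D_L}$ by Lemma \ref{lem:twist}(i), a contradiction.

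\emph{Assume that $K\ne1$.} Then $F^*(C_S(\bar x))$ is not a $p$-group, and $\bar D$ is a defect group of a central $p'$-extension of $C_S(\bar x)$. Going through these centralisers leaves the following possibilities. For the sporadic groups, compare the radical subgroups in \cite{AD} and the inertial quotients in \cite{Sa}.
\[
\begin{array}{l|l|l|l}
\bar D&S&K&A\\\hline
3^2&HS&2&SD_{16}\\
&He,\ J_4&2^2,\ 2^3&GL_2(3)\\
&Suz,\ O'N,\ HN&A_6&\text{contains }C_4\\
&Fi_{24}'&G_2(3)&C_4\\
&Co_1,\ F_4(2),\ {}^2E_6(2)&U_4(3),\ S_6,\ U_4(2)&D_8\\
&{}^2E_6(2)&G_2(2)&Q_8\\
&B&U_4(3).2^2&SD_{16}\\
3^{1+2}&J_4,\ Co_1,\ M&2,\ A_6,\ G_2(3)&\text{inverts }Z(\bar D)\\
5^2&Fi_{23},\ Fi_{24}',\ {}^2E_6(2)&2,\ A_4,\ 3&4S_4\\
&B,\ M&S_5,\ U_3(5)&4S_4\\
&Co_1&A_5&4\times S_3\\
7^2&B,\ M&2^2,\ L_2(7)&3\times2S_4
\end{array}
\]
We check that $E$ contains an element that inverts $Z(\bar D)$, and that this element is a square in $E$ whenever $\Out(S)\ne1$. This is the required contradiction.

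If $K$ is simple of Lie type in characteristic $p$, then the character of defect zero is unique, and $E=A$. If $K$ is $2$, $S_5$ or $G_2(2)$, then $|A:E|\le2$. If $K$ is $3$ or $A_4$, or if $S=He$, then $|A:E|\le3$, so $E$ contains $Q_8$. For $J_4$ with $K=2^3$ and for $B$ with $K=2^2$, the central involution of $SL_2(3)$ fixes all the characters concerned, since $Q_8$ embeds neither in $GL_3(2)$ nor in $S_4$. For $F_4(2)$ and $B$ with $p=3$, an element of order $4$ of $A$ is induced by an element that centralises $K$. For $F_4(2)$, that element lies in a subgroup $A_6$ that centralises $K$, so it centralises the double cover of $K$. For $B$, its square does so.
\end{proof}

\begin{lem}\label{lem:resttwo}
The situation of this section does not occur.
\end{lem}

\begin{proof}
We have $p=2$, so all the maps $\tau_Q$ are trivial and $z\in Z(\cF_H)$. Factor out the central subgroup $O_2(C_H(L))$. We may then assume that $|Z(L)|$ is $1$ or $3$, that $z$ is an involution, and that $H=L$ or $H/Z(L)=S.2$. A non-nilpotent fusion system on a four-group or a dihedral group has trivial centre. So $z$ is outer whenever $D_L$ is such a group.

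If $L$ is alternating, then $L\ne A_6$, and $\cF_H$ is the fusion system of $A_{2w}$ or $S_{2w}$ for some $w\ge2$ \cite{Ja}. Its centre is trivial. The non-principal $2$-blocks of the Tits group have defect zero.

\emph{Triple covers.} Here $z$ is inner unless $S=U_4(3)$, since the outer involutions of the other groups invert the centre. This disposes of $A_6$ and $A_7$. The non-cyclic defect groups that are not Sylow subgroups are four-groups or dihedral groups. For the sporadic groups, see \cite[\S5.7]{Mac}. For $O_7(3)$, this follows from the involution centralisers: $2.U_4(3).2$, $(2^2\times U_4(2)).2$, and a third one whose generalised Fitting subgroup is a $2$-group. In $U_4(3)$ and $G_2(3)$, all involution centralisers are of that last kind, so no such defect groups occur. Hence $\bar D$ is a Sylow subgroup. Now use the following subgroups.
\[
\begin{array}{llll}
M_{22}:\ 2^4{:}A_6&J_3:\ 2^4{:}GL_2(4)&McL:\ 2^4{:}A_7&Suz:\ 2^{4+6}{:}3A_6\\
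O'N:\ 4^3.L_3(2)&Fi_{22}:\ 2^{10}{:}M_{22}&Fi_{24}':\ 2^{11}.M_{24}&U_4(3):\ 2^4{:}A_6\\
G_2(3):\ 2^3.L_3(2)&O_7(3):\ 2^6{:}A_7
\end{array}
\]
Each is the normaliser of a self-centralising $2$-subgroup $Q$, and has trivial centraliser in $\Aut(S)$. The block $f_Q$ is determined by $\zeta$, so $N_L(Q)$ fixes it. Since $C_H(Q)=Z(Q)Z(L)\langle z\rangle$, the group $N_L(Q)$ centralises $z$, a contradiction.

\emph{Sporadic groups.} By Landrock \cite{La}, the non-principal blocks with non-cyclic defect groups are as follows.
\[
\begin{array}{l|l}
D_L&S\\\hline
2^2&M_{12},\ J_2,\ HS,\ Ru,\ Fi_{24}'\\
D_8&Suz,\ He,\ O'N,\ Co_1,\ Fi_{23},\ Fi_{24}',\ B\\
SD_{16}&HN,\ M\\
2^3&Co_3\\
\text{Sylow subgroup of }2.A_8&Ly
\end{array}
\]
In each of $HN$, $M$, $Co_3$ and $Ly$, there is only one class of involutions whose centraliser has a non-principal block of defect greater than $1$. The centralisers are $2.HS.2$, $2.B$, $2\times M_{12}$ and $2.A_{11}$, and that block is unique. So all the involutions of $D_L$ are conjugate in the fusion system of $f$, whose centre is therefore trivial. Hence $z$ is outer in every case.

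Then $f_{\langle z\rangle}$ is a non-principal block of $C_L(z)$ with defect group $D_L$, and its fusion system contains that of $f$. The centralisers of outer involutions are as follows.
\[
\begin{array}{lll}
M_{12}:\ 2\times A_5&J_2:\ L_3(2){:}2&HS:\ S_8,\ 2^4.S_5\\
Suz:\ J_2{:}2,\ M_{12}{:}2&He:\ 3.S_7&O'N:\ J_1\\
HN:\ S_{10}&Fi_{24}':\ Fi_{23},\ 2^2.U_6(2){:}S_3
\end{array}
\]
None of them has a non-principal block with defect group $2^2$ or $SD_{16}$, and $J_1$ has abelian Sylow subgroups. Their non-principal blocks with defect group $D_8$ have two simple modules, hence two classes of involutions in the fusion system. On the other hand, the blocks of $Suz$, $He$ and $Fi_{24}'$ with defect group $D_8$ have three simple modules, hence one class of involutions \cite{La,Mac}. This is the final contradiction.
\end{proof}

\section{Obtaining a Morita equivalence}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:reduced}]
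Let $(G,e)$ be a minimal pair in the given class. Part (i) is Theorem \ref{thm:isolated}. If (ii) fails, choose $z\in Z(\cF)\setminus Z(G)$ with $z^p\in Z(G)$. By Lemmas \ref{lem:principal}, \ref{lem:lietwo} and \ref{lem:resttwo}, the element $z$ centralises every component. It centralises $Q=O_p(G)\le D$, and $O_{p'}(G)$ is central. So $z$ centralises $F^*(G)$, which forces $z\in Q$. By Lemma \ref{lem:min}, the block $e_Q$ of the normal subgroup $C_G(Q)$ is $G$-stable. Hence
\[
G=N_G(Q,e_Q)\le C_G(Q)C_G(z)=C_G(z),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Blocks and subpairs are defined over $k$, so we begin over that field. The hypothesis gives $P\le Z(\cF)$. Choose $(G',e')$ as in Theorem \ref{thm:reduced}. By (B1), the subgroup $P$ corresponds to a central subgroup $P'$ of the fusion system of $e'$, and $kC_G(P)e_P$ is basically equivalent to $kC_{G'}(P')e'_{P'}$. Since $P'\le Z(G')$, the latter algebra is $kG'e'$. So $kC_G(P)e_P$ is basically equivalent to $kGe$. By (B2), this equivalence lifts to $W(k)$. Extending scalars from $W(k)$ to $\ringO$ gives the required equivalence
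\[
\ringO Ge\ \sim\ \ringO C_G(P)e_P.\qedhere
\]
\end{proof}

\end{document}
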